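\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathscr A}\newcommand{\cE}{\mathscr E}
\newcommand{\cK}{\mathscr K}\newcommand{\cO}{\mathscr O}
\newcommand{\cQ}{\mathscr Q}\newcommand{\cW}{\mathscr W}
\newcommand{\cX}{\mathscr X}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Mat}{Mat}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
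\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{expl}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Modular vector bundles of minimal rank]{Modular vector bundles of minimal rank on hyperk\"ahler fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
O'Grady proved existence and uniqueness of slope-stable vector bundles of rank $r^2$, with first Chern class of divisibility $r$, on a generic polarized hyperk\"ahler variety of Type $K3^{[2]}$. He assumed a specific value for the discriminant and a congruence on the degree. We remove both assumptions. On any manifold of Type $K3^{[2]}$, and for any K\"ahler class, every stable modular bundle with such rank and first Chern class is a tensor product of O'Grady's bundles of pairwise coprime ranks. On a generic polarized variety we list these bundles completely. The proof extracts from a cuspidal Lagrangian fiber a linear system along the first Painlev\'e equation, and from that system a solution of the pentagon relation at a root of unity.
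\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and motivation}
Let $X$ be a hyperk\"ahler (HK) manifold of Type $K3^{[2]}$, with Beauville--Bogomolov--Fujiki form $q$. A vector bundle $\cE$ on $X$ is \emph{modular} if its discriminant $\Delta(\cE)=c_2(End\,\cE)$ is a multiple of $c_2(X)$, see \cite[Remark 1.3]{OG22}. The rank of a modular bundle divides the square of a generator of the ideal $q(c_1(\cE),H^2(X;\ZZ))$, by \cite[Proposition 2.3]{OG22}. The main theorem of that paper concerns the extremal case.

Let $\cK^i_e$ be the moduli space of polarized HK's $(X,h)$ of Type $K3^{[2]}$ such that $h$ has square $e$ and divisibility $i\in\{1,2\}$. Given $r=\rho k$ with $\rho$ and $k$ coprime, consider the condition
\begin{equation}\tag{$C_\rho$}
\begin{cases}
2e+5i^2k^2\equiv 0\pmod{\rho}&\text{if $\rho$ is odd,}\\
e+10k^2+2\rho(\rho-2)\equiv0\pmod{8\rho}&\text{if $\rho$ is even.}
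\end{cases}
\end{equation}
In this notation \cite[Theorem 1.4]{OG22} says the following. If $r\equiv i\pmod 2$ and $(C_r)$ holds, then a generic $(X,h)$ in $\cK^i_e$ carries exactly one stable vector bundle $\cE$ with
\begin{equation}\label{rango}
r(\cE)=r^2,\qquad c_1(\cE)=\frac ri\,h,
\end{equation}
and
\begin{equation}\label{discbase}
\Delta(\cE)=\frac{r^2(r^2-1)}{12}\,c_2(X).
\end{equation}
O'Grady later extended the theorem to Type $K3^{[n]}$ \cite{OG24}, and Markman deformed the associated projective bundles to all manifolds of that type \cite{Ma24}; see \cite{OG26} for a survey. In these results the discriminant is prescribed. On a $K3$ surface it has to be, because stable bundles of given rank $\ge2$ and given determinant have unbounded discriminant. We show that in dimension four modularity alone leaves finitely many bundles, and we find all of them.

\subsection{Main results}
Let $r\ge2$. A vector bundle $\cE$ on $X$ has \emph{level $r$} if
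\[
r(\cE)=r^2\qquad\text{and}\qquad q(c_1(\cE),H^2(X;\ZZ))+r^2\ZZ=r\ZZ .
\]
For example \eqref{rango} implies that $\cE$ has level $r$. A stable bundle of level $r$ is \emph{basic} if \eqref{discbase} holds. A \emph{coprime factorization} of $r$ is a set $\mathbf r=\{r_1,\dots,r_s\}$ of pairwise coprime integers greater than $1$ with product $r$.

\begin{thm}\label{struttura}
Let $X$ be any HK manifold of Type $K3^{[2]}$ and $\omega$ any K\"ahler class. Let $\cE$ be an $\omega$ slope-stable modular vector bundle of level $r$. There is a unique coprime factorization $\mathbf r(\cE)=\{r_1,\dots,r_s\}$ of $r$ such that
\[
\cE\cong\cE_1\otimes\dots\otimes\cE_s
\]
with $\cE_j$ basic of level $r_j$. In particular
\begin{equation}\label{discgen}
\Delta(\cE)=\frac{r^4}{12}\sum_{j=1}^s\Big(1-\frac1{r_j^2}\Big)\,c_2(X).
\end{equation}
Moreover $H^1(X,End\,\cE)=0$, and two such bundles with the same $c_1$ and the same factorization are isomorphic.
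\end{thm}

\begin{thm}\label{conteggio}
Let $[(X,h)]\in\cK^i_e$ and let $r\ge2$ be a multiple of $i$. Let $M$ be the set of isomorphism classes of $h$ slope-stable modular vector bundles satisfying \eqref{rango}.
\begin{enumerate}
\item If $r\not\equiv i\pmod 2$, then $M$ is empty.
\item If $r\equiv i\pmod2$, then $\cE\mapsto\mathbf r(\cE)$ is an injection of $M$ into the set of coprime factorizations $\mathbf r$ of $r$ such that $(C_\rho)$ holds for every $\rho\in\mathbf r$. It is a bijection if $(X,h)$ is generic.
\end{enumerate}
\end{thm}

The sum in \eqref{discgen} exceeds $1$ when $s\ge2$. This gives the following consequence.

\begin{crl}
On every $(X,h)$, the existence of a stable bundle satisfying \eqref{rango} and \eqref{discbase} forces $r\equiv i\pmod2$ and $(C_r)$. If $r$ is a prime power, then every stable modular bundle satisfying \eqref{rango} satisfies \eqref{discbase}.
\end{crl}

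The first assertion answers the question raised in \cite[Remark 1.6]{OG22}, without the additional hypothesis on $\chi(End^0\cE)$ proposed there. The second shows, for instance, that on a generic variety of lines on a cubic fourfold, or a generic Debarre--Voisin variety, the tautological quotient bundle is the only stable modular bundle of rank $4$ with $c_1=h$.

\begin{expl}
For $r=6$ a generic point of $\cK^2_{38}$ carries exactly two bundles as in Theorem~\ref{conteggio}, with discriminants $105\,c_2(X)$ and $177\,c_2(X)$. For $r=12$ a generic point of $\cK^2_{86}$ carries exactly one, with factorization $\{3,4\}$, although $(C_{12})$ fails.
\end{expl}

\begin{rmk}
We treat locally free sheaves on fourfolds only. The dimension is used above all in Lemma~\ref{verticali}. We make no claim of existence on special polarized varieties.
\end{rmk}

\subsection{Outline of the paper}
In Section~\ref{sec:twistor} we use Verbitsky's theory to move the algebra $End\,\cE$ to any sufficiently general HK manifold. In Section~\ref{sec:fibre} we move it to a non projective manifold with a Lagrangian fibration. We show that there it is determined by $r$ rational numbers, its \emph{exponents}, which are read off a nodal fiber. The use of Lagrangian fibers and of monodromy comes from \cite{OG22}; the new point is that $\cE$ may be unstable on all singular fibers.

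The algebra also extends in the directions which destroy the fibration. In Section~\ref{sec:cuspide} we rescale such a deformation near a cuspidal fiber and obtain a linear system along the first Painlev\'e equation. In Section~\ref{sec:pentagono} we show that its exponents define a recurrence of period five, and in Section~\ref{sec:algebra} we classify these recurrences. The theorems are proved in Section~\ref{sec:fine}.

Several ideas in Sections~\ref{sec:cuspide}--\ref{sec:algebra} have antecedents. Following a Painlev\'e transcendent through Boutroux's five sectors is a classical approach to the connection problem \cite{JK,Ki}; for the five-term recurrence in that setting see \cite{LR}. That hyperholomorphic bundles on integrable systems should be governed by wall-crossing identities is a proposal of Gaiotto, Moore and Neitzke \cite{GMN}. The solution attached to a basic bundle is the cyclic quantum dilogarithm of Faddeev and Kashaev \cite{FK}. We use no results from these papers.

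\subsection{Conventions}
All HK manifolds are of Type $K3^{[2]}$, and stability is slope-stability. We let $\Lambda=H^2(X;\ZZ)$. It has index $2$ in $\Lambda^\vee$. By Eichler's criterion a primitive vector of $\Lambda$ is determined up to isometry by its square and divisibility. Up to sign, every isometry between two such lattices is a parallel transport operator \cite[Section 9]{Ma11}. We write $\ii=\sqrt{-1}$.

\section{Azumaya algebras and twistor paths}\label{sec:twistor}
\subsection{Classes of level $r$}
Let $\cA$ be an Azumaya algebra on $X$, with traceless part $\cA^0$. The obstruction to lifting its structure group to the special linear group is a class $\beta(\cA)\in\Lambda_\QQ/\Lambda$. It is additive in tensor products, and $\beta(End\,\cE)=c_1(\cE)/r(\cE)$. The algebra is of the form $End\,\cE$ if and only if $\beta(\cA)$ is represented by a $(1,1)$ class.

\begin{dfn}
A class $B\in\Lambda_\QQ/\Lambda$ has \emph{level $r$} if $B=\alpha/r$, where $\alpha\in\Lambda^\vee$, $q(\alpha,\Lambda)+r\ZZ=\ZZ$, and $\alpha\in\Lambda$ exactly when $r$ is odd. It is \emph{basic} if in addition
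\begin{equation}\label{classebase}
q(\alpha)+\tfrac12(r-1)^2+2\equiv0\pmod{2r}.
\end{equation}
\end{dfn}

The left hand side of \eqref{classebase} is an even integer, well defined modulo $2r$. A coprime factorization $\{r_j\}$ of $r$ determines a decomposition $B=\sum B_j$, where $B_j$ is the component of $B$ at the primes dividing $r_j$. The class $B_j$ is a multiple of $B$ and has level $r_j$.

\begin{lmm}\label{reticolo}
\begin{enumerate}
\item Let $\alpha\in\Lambda^\vee$ with $q(\alpha,\Lambda)+r\ZZ=\ZZ$. After adding an element of $r\Lambda$, the vector $\alpha$ is primitive in $\Lambda^\vee$, $q(\alpha)>0$, and $q(\alpha,f)=1$ for some isotropic $f\in\Lambda$.
\item If $\cE$ is a modular bundle of level $r$, then $\beta(End\,\cE)$ has level $r$.
\end{enumerate}
\end{lmm}
\begin{proof}
(1) Let $a,b$ be the coordinates of $\alpha$ in a hyperbolic summand of $\Lambda$. Arrange that $b\gg0$, and then that $a\gg0$ is prime to those prime factors of $b$ which do not divide $r$. Then $\alpha$ is primitive of positive square. By Eichler's criterion it is isometric to a vector with $a=1$, and $f$ exists.

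(2) Write $c_1(\cE)=r\alpha$. If $\alpha\notin\Lambda$, then $r$ is even. Suppose that $\alpha\in\Lambda$. The question is topological. After twisting $\cE$, deforming, and possibly dualizing, we may assume that $X=S^{[2]}$ and that $\alpha$ comes from a class of degree $1$ on a smooth elliptic curve $C\subset S$. The surface $C^{(2)}\subset X$ is Lagrangian and ruled over $C$, hence $c_2(X)\cdot C^{(2)}=0$. Also $\alpha^2\cdot C^{(2)}=1$. Thus $\Delta(\cE)\cdot C^{(2)}=0$ reads $2r^2c_2(\cE)\cdot C^{(2)}=(r^2-1)r^2$, and $r$ is odd.
\end{proof}

\begin{dfn}
A \emph{minimal algebra of level $r$} on $(X,\omega)$ is an Azumaya algebra $\cA$ of rank $r^4$ which is polystable as a vector bundle, and such that $c_2(\cA)\in\QQ c_2(X)$ and $\beta(\cA)$ has level $r$. It is \emph{basic} if $c_2(\cA)$ is given by \eqref{discbase}.
\end{dfn}

If $\cE$ is as in Theorem~\ref{struttura}, then $End\,\cE$ is minimal. A tensor product of minimal algebras of pairwise coprime levels is minimal.

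\subsection{Transport}
We say that $(X,\omega)$ is \emph{general} if no non zero class in $\NS(X)$ is orthogonal to $\omega$. The next result is due to Verbitsky \cite{V96,V97}; for algebras see Markman \cite[Section 6]{Ma20}.

\begin{prp}\label{trasporto}
Let $(X,\omega)$ and $(X',\omega')$ be general, and let $g$ be a parallel transport operator from $X$ to $X'$. There is a bijection between isomorphism classes of polystable Azumaya algebras with $c_2\in\QQ c_2(X)$ on $(X,\omega)$ and the analogous classes on $(X',\omega')$. It respects tensor products, ranks, the ratio $c_2(\cA)/c_2(X)$ and the numbers $h^p(\cA)$, and it acts as $g$ on $\beta$.
\end{prp}
\begin{proof}
The Hermite--Einstein connection of such an algebra is hyperholomorphic \cite[Theorem 2.5 and Section 5]{V96}. The multiplication is parallel, and so are isomorphisms. This gives a bijection between any two fibers of a twistor line, which preserves $h^p$ \cite[Section 8]{V96}. The twistor lines of $\omega$ and $\omega'$ contain fibers with trivial Picard group. These can be joined, compatibly with $g$, by a chain of twistor lines meeting at manifolds with trivial Picard group \cite[Section 10.1]{V97}. On such a manifold polystability does not depend on the K\"ahler class.
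\end{proof}

\begin{crl}\label{esistenza}
If $(X,\omega)$ is general, every basic class is the class of a basic algebra.
\end{crl}
\begin{proof}
Choose $\alpha$ as in Lemma~\ref{reticolo}, and let $i\in\{1,2\}$ be congruent to $r$ modulo $2$. Then $i\alpha\in\Lambda$ is primitive of divisibility $i$, and \eqref{classebase} is $(C_r)$ for $e=q(i\alpha)$. Take O'Grady's bundle on a very general member of $\cK^i_e$, and transport its endomorphism algebra or the opposite algebra.
\end{proof}

\section{Minimal algebras on a Lagrangian fibration}\label{sec:fibre}
\subsection{Main result}
Let $f\in\Lambda$ be primitive and isotropic. In this section and the next, $X$ is very general among the HK manifolds on which $f$ has type $(1,1)$. Thus $\Pic X=\ZZ f$, the K\"ahler cone is the positive cone, and every $(X,\omega)$ is general. By \cite[Theorems 1.3 and 1.5]{Ma14}, after a change of sign $f$ defines a Lagrangian fibration $\pi\colon X\to\PP^2$. It is a Tate--Shafarevich twist of the compactified Jacobian of the family of genus $2$ curves $C_z$, $z\in\PP^2$, on a very general double plane; compare \cite[Proposition B.4]{OG22}. The two fibrations are isomorphic locally over $\PP^2$, so $\pi$ is locally projective. The discriminant $D$ is dual to the branch sextic. We normalize $\omega$ and the symplectic form $\sigma$ so that $q(f,\omega)=q(\sigma,\bar\sigma)=1$.

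We recall the structure of the fibers $X_z$, see \cite{AK80,AK90}. The group $G_z=\Pic^0(C_z)$ acts on $X_z$ with an open orbit. Let $\Gamma_z=H^1(C_z;\ZZ)=\pi_1(G_z)$. Each $\eta\in\Gamma_z$ defines, near $X_z$, a vertical vector field $\xi_\eta$ whose flow has period $1$. For $z\notin D$, a class $a\in\Lambda$ restricts to $q(a,f)\theta$, where $\theta=\la\,,\ra$ is the principal polarization.

Let $z$ be a smooth point of $D$, with vanishing cycle $\gamma$. Then $\Gamma_z=\gamma^\perp$. The normalization of $X_z$ is ruled over the elliptic curve $\widetilde C_z$, and $X_z$ is obtained from it by gluing two disjoint sections $S_0,S_\infty$ of self-intersection $0$. The field $\xi_\gamma$ generates the subgroup $\CC^*\subset G_z$, which rotates the rulings. The extension class of $G_z$ is the difference of the two points of $\widetilde C_z$ over the node. It is non zero, and tends to $0$ as $z$ approaches a cusp of $D$. Hence for very general $z\in D$ it is not torsion, and then $G_z$ is \emph{anti-affine}, i.e.~it has only constant regular functions.

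A minimal algebra $\cA$ of level $r$ is \emph{transverse} if $q(\beta(\cA),f)\equiv d/r \pmod\ZZ$ with $d$ prime to $r$.

\begin{prp}\label{svanimento}
If $\cA$ is a transverse minimal algebra, then $\pi_*\cA^0=R^1\pi_*\cA^0=0$.
\end{prp}

\subsection{Line bundles on vertical divisors}
Since $\NS(X)=\ZZ f$ and $q(f)=0$, every curve in $X$ lies in a fiber. Moreover every surface $Z\subset X$ satisfies
\begin{equation}\label{superficie}
\int_Z\sigma\bar\sigma=\int_Zf\omega .
\end{equation}
Indeed $\int_Zab=q(Ta,b)$ for a rational endomorphism $T$ of $H^2(X)$ which has $\sigma$ as an eigenvector. As $\sigma$ is very general, $T$ is scalar on $f^\perp$, which contains both $\sigma$ and $f$.

\begin{lmm}\label{verticali}
Let $D'\subset\PP^2$ be an irreducible curve, let $L$ be a line bundle on a desingularization of $\pi^{-1}(D')$, and let $z\in D'$ be generic. If $D'\ne D$, then $c_1(L_z)=0$. If $D'=D$, then $c_1(L_z)$ is a multiple of $S_0$.
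\end{lmm}
\begin{proof}
Let $D'=D$. If $L\cdot S_0\neq0$, then the elliptic surface swept out by the curves $S_0$ has a multisection. Its image in $X$ is a curve not contained in a fiber, which is impossible.

Let $D'\ne D$ and suppose that $c_1(L_z)\ne0$. Let $K\subsetneq G_z$ be the identity component of the kernel of $c_1(L_z)$, and let $K'$ be its $\theta$-orthogonal complement. For $x\in X_z$ let $\iota_x$ be the inversion with center $x$. The points $x$ such that $\iota_x^*L_z\otimes L_z^{-1}$ is trivial along $K'$ form a finite non empty union of translates of $K$. The construction is algebraic locally over the base, so these translates sweep out a closed analytic subset $Z\subset X$. It cannot be a curve. Hence $K$ is an elliptic curve and $Z$ is a surface.

In a local coordinate $z$ on $D'$, the restriction of $\sigma$ to $\pi^{-1}(D')$ is $dz\wedge a_z$, where $a_z$ is a $1$-form on $X_z$. Take norms in the flat metric $\theta$. Fujiki's formula for $\int_X\sigma\bar\sigma\omega f$, and \eqref{superficie} divided by $\theta\cdot Z_z$, give respectively
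\[
\int_{D'}\|a_z\|^2\,\ii\, dz\wedge d\bar z=\deg D',\qquad
\int_{D'}\|a_{z|K}\|^2\,\ii\, dz\wedge d\bar z=\deg D'.
\]
So $a_z$ vanishes on $K'$. In other words $\Pic^0(C_z)$ has an elliptic quotient along $D'$, and the tangent line to $D'$ in $T_z\PP^2=H^0(K_{C_z})$ is spanned by the differential $v$ of that quotient.

This does not happen for a very general sextic $F$. Write $F=F_0(x_0,x_1)+x_2F_1(x_0,x_1)+\cdots$, where $z$ is the line $x_2=0$. Then $v$ is a linear form, and moving $z$ in the direction $v$ changes $F_0$ by $vF_1$. The first condition says that $F_0$ lies on one of countably many $GL_2$-invariant smooth germs of hypersurfaces in $\Sym^6\CC^2$; the germ and $F_0$ determine $v$. The second says that $vF_1$ is tangent to the germ. Since $F_0$ has simple roots, $v\cdot\Sym^5\CC^2+\mathfrak{gl}_2F_0=\Sym^6\CC^2$, so this is a non trivial condition on $F_1$. The pairs $(F,z)$ in question therefore lie in countably many subvarieties of codimension $2$. For very general $F$ they contain no curve $\{F\}\times D'$.
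\end{proof}

\subsection{Proof of Proposition~\ref{svanimento}}
Let $z$ be a very general point of an irreducible curve $D'$. Let $\cA_z=\cA_{|X_z}$, and let $\nu\colon P\to X_z$ be the normalization. We will show that $H^0(\cA_z)=\CC$.

\emph{Step 1: $\nu^*\cA_z$ is an iterated extension of $G_z$-invariant line bundles.}
On a projective surface with abelian fundamental group, a semistable bundle with numerically trivial $c_1$ and $c_2$ is an iterated extension of flat line bundles, by \cite[Theorem 2]{Si} and Donaldson's theorem. We have $c_2(\nu^*\cA_z)=0$ because $c_2(X)f^2=0$. Apply Lemma~\ref{verticali} to the determinants of the terms of the relative Harder--Narasimhan filtration. If $D'\ne D$ we find that $\cA_z$ is semistable, and we are done.

If $D'=D$, each Harder--Narasimhan factor $\cQ$ has $c_1(\cQ)\in\ZZ S_0$. Hence $\mathrm{ch}_2(\cQ)\le0$ by Bogomolov's inequality. These numbers add up to $0$, so $\Delta(\cQ)=0$ and $\cQ$ is locally free. Then $End\,\cQ$ is an extension of flat line bundles, and is trivial on the rulings. It follows that $c_1(\cQ(-mS_0))=0$ for some integer $m$, and the quoted result applies to $\cQ(-mS_0)$.

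\emph{Step 2: the action of $G_z$ lifts to the algebra $\cA_z$.}
Call a bundle on a complete $G_z$-variety homogeneous if it is isomorphic to all its translates. Given finitely many homogeneous bundles, the simultaneous lifts of elements of $G_z$ form an algebraic group. Its largest anti-affine subgroup $H$ is connected and commutative, maps onto the anti-affine group $G_z$, and has only trivial linear representations \cite{Br}. Thus $H$ fixes all morphisms and all extension classes between the given bundles. By Step 1 it follows that $\nu^*\cA_z$ is homogeneous. The corresponding group $H$ preserves the multiplication, and in the nodal case the gluing along $S_0$ and $S_\infty$. So $H$ acts on the algebra $\cA_z$.

\emph{Step 3.} Lift $\Lie G_z$ linearly to $\Lie H$. Then $\eta\in\Gamma_z\subset\Lie G_z$ acts by an automorphism $a_\eta$ of $\cA_z$ over the identity of $X_z$, which fixes all global sections. Locally $a_\eta=\Ad(e_\eta)$ with $\det e_\eta=1$. Continuation along a loop $\eta'$ multiplies $e_\eta$ by the value of the obstruction class on the torus $\eta\times\eta'$. This value is $\zeta_0^{\la\eta,\eta'\ra}$, where $\zeta_0=\exp(\pm2\pi\ii d/r)$. In particular, with the appropriate sign,
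\begin{equation}\label{heis}
e_\eta e_{\eta'}=\zeta_0^{\la\eta,\eta'\ra}e_{\eta'}e_\eta\qquad(\eta,\eta'\in\Gamma_z).
\end{equation}
If $z\notin D$, then \eqref{heis} is the irreducible Heisenberg representation of dimension $r^2$, which is projectively unique. Hence $H^0(\cA_z)=\CC$, and the lines $\CC e_\eta$ give a decomposition
\begin{equation}\label{torsione}
\cA_z=\bigoplus_{L\in\Pic^0(X_z)[r]}L .
\end{equation}

Let $z\in D$. Continuation along a loop $\eta'$ with $\la\gamma,\eta'\ra=1$ shows that the spectrum of $e_\gamma$ is invariant under multiplication by $\zeta_0$. By \eqref{heis} each generalized eigenspace of $e_\gamma$ is preserved by all the $e_\eta$, and each invariant subspace has dimension divisible by $r$. Therefore:
\begin{itemize}
\item[$(*)$] $e_\gamma$ has $r$ eigenspaces, each of dimension $r$ and irreducible under the $e_\eta$. The loop $\eta'$ permutes them cyclically.
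\end{itemize}
A global section of $\cA_z$ commutes with the $e_\eta$. By $(*)$ it is a scalar.

We have proved that $H^0(\cA^0_z)=0$ outside a finite subset of $\PP^2$. The same holds for $H^2$ by duality, and for $H^1$ because $\chi(\cA^0_z)=0$. So $R\pi_*\cA^0$ is locally a complex of free modules in degrees $0,1,2$ which is exact in codimension one. By the acyclicity lemma it is exact in degrees $0$ and $1$.\qed

\subsection{Exponents}\label{subsec:esponenti}
Let $\cA$ be transverse and let $\Omega\subset\PP^2$ be a Stein open set. Then $H^0(\cA^0)=H^1(\cA^0)=0$ on $X_\Omega:=\pi^{-1}(\Omega)$. Hence every vector field $\xi$ on $X_\Omega$ lifts uniquely to a derivation $\hat\xi$ of $\cA$, and the lifting respects brackets. From now on $a_\eta$ denotes the time-one flow of $\hat\xi_\eta$. It is defined near $X_z$, and \eqref{heis} and $(*)$ hold by the same argument as before.

The decomposition \eqref{torsione} holds locally over $\PP^2\setminus D$. In fact $\pi_*(\cA\otimes L^{-1})$ is reflexive of rank one, and a local generator is an invertible element of $\cA\otimes L^{-1}$ in codimension one, hence everywhere. Declare horizontal the local sections $s$ of the summands such that $s^r=1$. This defines a flat algebra connection $\nabla$ on $X\setminus\pi^{-1}(D)$, with finite monodromy. Its horizontal sections are algebraic over the meromorphic functions, because $\pi$ is locally projective. So they have moderate growth along $\pi^{-1}(D)$. By uniqueness $\hat\xi=\nabla_\xi$, and $a_\eta^r=1$.

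Let $z$ be a smooth point of $D$. The field $\xi_\gamma$ vanishes on the singular curve of $X_z$. At a point of that curve the flow of $\hat\xi_\gamma$ is $\tau\mapsto\Ad\exp(2\pi\ii\tau u)$ for a traceless matrix $u$ fixed by all the $a_\eta$. By $(*)$ the matrix $u$ has $r$ eigenvalues, each of multiplicity $r$. They can be labelled so that
\begin{equation}\label{etichette}
u_{j+1}-u_j\equiv\frac1r\pmod\ZZ\quad(j\in\ZZ/r),\qquad\sum_ju_j=0 .
\end{equation}
We call them the \emph{exponents} of $\cA$. They are locally constant in $z$, and change sign with $\gamma$. The exponents of a tensor product are the sums of exponents of the factors.

\begin{prp}\label{unicita}
Let $\cA,\cA'$ be transverse minimal algebras of level $r$ whose classes are congruent modulo $\QQ f$. If they have the same exponents, they are isomorphic.
\end{prp}
\begin{proof}
We have $\cA^{op}\otimes\cA'=End\,\cW$ for a vector bundle $\cW$. Locally $\cA=End\,\cE$, $\cA'=End\,\cE'$ and $\cW=Hom(\cE,\cE')$. For $z\notin D$ the algebras $\cA_z,\cA'_z$ are isomorphic. So $\cW_z\cong\cA_z\otimes L_z$, with $L_z$ determined up to $r$-torsion. Since $\det\cW_z$ is trivial, $L_z^r$ is a monodromy invariant torsion point of $\Pic^0(X_z)$. It is zero by the Picard--Lefschetz formula, because the vanishing cycles span $\Gamma_z$. Hence $\pi_*\cW$ is a line bundle, and a local generator $\phi\colon\cE\to\cE'$ is invertible over $\PP^2\setminus D$. It suffices to show that $\phi$ is invertible on $X_z$ for generic $z\in D$.

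The restriction $\phi_z$ is not zero. As $\Pic X=\ZZ f$, we may choose the local frames so that $\det\phi$ is constant on fibers. By uniqueness of lifts, $\phi$ then intertwines the traceless lifts of vertical vector fields to $\cE$ and $\cE'$. So $\phi_z$ has constant rank on the open orbit. Near a singular point of $X_z$, choose frames in which the flows lifting $\xi_\gamma$ are linear and diagonal. An entry of $\phi$ has weight $u_j-u_k$. This is an integer only if $j=k$, so all non zero entries are invariant under the flow. Hence $\phi_z$ has constant rank on all of $X_z$. Its kernel is preserved by the $e_\eta$, and therefore it is zero by $(*)$.
\end{proof}

\section{From a cuspidal fiber to the first Painlev\'e equation}\label{sec:cuspide}
\subsection{Main result}
Give the variables $x,y,t,\ep$ weights $2,3,4,5$, and let
\[
\partial=y\,\partial_x+(6x^2+t)\,\partial_y,\qquad b=\tfrac12y^2-2x^3-tx .
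\]
The flow of $\partial+\ep\partial_t$ is given by
\begin{equation}\label{painleve}
x'=y,\qquad y'=6x^2+t,\qquad t'=\ep .
\end{equation}
For $\ep\ne0$ this is the first Painlev\'e equation. For $\ep=0$ the trajectories lie on the cubics $y^2=4x^3+2tx+2b$. All solutions are meromorphic on $\CC$, and those with a pole at the origin form a holomorphic family parametrized by $\ep$, $t(0)$ and one free Laurent coefficient \cite[Chapter 1]{GLS}.

\begin{dfn}
A \emph{Painlev\'e system of order $r$} is a traceless $r\times r$ matrix $A$ of polynomials in $x,y,t,\ep$ with the following properties.
\begin{enumerate}
\item There are rational numbers $l_j$ such that $A_{jk}$ is weighted homogeneous of degree $1+l_j-l_k$.
\item The monodromy of $Y'=AY$ around every pole of every solution of \eqref{painleve} is multiplication by a fixed primitive $r$-th root of unity.
\end{enumerate}
Its \emph{exponents} are the eigenvalues of $A/\sqrt{12x}$ at a point $(x,0,-6x^2,0)$ with $x\neq0$, that is, at the node of a cubic. They are defined up to a common sign.
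\end{dfn}

\begin{prp}\label{riduzione}
The exponents of a transverse minimal algebra of level $r$ are those of a Painlev\'e system of order $r$.
\end{prp}

The proof occupies the rest of the section.

\subsection{A vector field on the deformation}
Let $0$ be a cusp of $D$ and let $\Omega$ be a small ball around it. The curves $C_z$ form a miniversal deformation of the cusp of $C_0$. So there are coordinates $(t,b)$ on $\Omega$, and $(x,y,t)$ on the total space of curves near the cusp, related as above.

The algebra $\cA$ extends to the twistor family of $(X,\omega)$. Let $\cX$ be the restriction of this family to $X_\Omega$, viewed as a formal deformation over $\CC[[\ep]]$. By Proposition~\ref{svanimento} and induction on the order, relative vector fields on $\cX$ lift uniquely to $\cA$, and the automorphisms $a_\eta$, $\eta\in\Gamma_0$, extend uniquely to $\cX$.

\begin{lmm}\label{hamilton}
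Let $\eta,\eta'$ be a basis of $\Gamma_0$. The fields $\xi_\eta,\xi_{\eta'}$ extend to commuting relative vector fields on $\cX$. They have multivalued Hamiltonians $H_\eta,H_{\eta'}$, and $\xi_{\eta'}(H_\eta)=c\ep+O(\ep^2)$ with $c\in\CC^*$.
\end{lmm}
\begin{proof}
The Kodaira--Spencer class is a non zero multiple of $\sigma^{-1}\omega$. So the connecting map $\delta\colon H^p(\cO_{X_\Omega})\to H^{p+1}(\cO_{X_\Omega})$ sends a function to the contraction of $\omega$ with its Hamiltonian field, up to a constant. Under Matsushita's isomorphism $R^1\pi_*\cO\cong\Omega^1_{\PP^2}$ \cite{Mat}, this is the de Rham differential. Since $\delta$ is a derivation of square zero, every element of $H^1(\cO_{X_\Omega})$ killed by $\delta$ is a closed form, hence lies in the image of $\delta$. It follows order by order that $H^0(\cO_\cX)=\CC[[\ep]]$ and $\ep H^1(\cO_\cX)=0$.

Apply the last equality to $\la\eta,\cdot\ra\in H^1(X_\Omega;\ZZ)$. We get a multivalued function $H_\eta$ with periods $\ep\la\eta,\cdot\ra$. By the description of $\delta$, its Hamiltonian field reduces to $\xi_\eta$, after rescaling the symplectic form. The same applies to $\eta'$. The bracket $\xi_{\eta'}(H_\eta)$ is single valued, hence constant, so the fields commute.

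The time-one flow of $\xi_{\eta'}$ is $\mathrm{id}+\ep v+O(\ep^2)$ for a vector field $v$ on $X_\Omega$. Computing the increase of $H_\eta$ along this flow gives
\[
\xi_{\eta'}(H_\eta)=\ep\la\eta,\eta'\ra+\ep\,v(H_\eta)+O(\ep^2).
\]
The field $v$ descends to a field on $\Omega$ tangent to $D$, which must vanish at the cusp. As $H_\eta$ is a function on $\Omega$ modulo $\ep$, evaluation on $X_0$ gives $c=\la\eta,\eta'\ra\neq0$.
\end{proof}

The Abel map embeds the total space of curves in $X_\Omega$, and sends the cusp to the point $o$ which represents its ideal $\mathfrak m$. The orbit $G_0\cdot o$ is the elliptic curve $\Pic^0(\widetilde C_0)$, so $\xi_\eta(o)\ne0$. This vector is transverse to the image of the Abel map. Indeed it is a locally trivial deformation of $\mathfrak m$, whereas a non zero tangent vector to $C_0$ at the cusp is not, because $\Hom(\mathfrak m,\cO)=\Hom(\mathfrak m,\mathfrak m)$. Hence near $o$ there are coordinates $(x,y,t,w)$ on $\cX$ such that $\xi_\eta=\partial_w$, and $\pi=(t,b)$ for $\ep=0$.

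Let $\xi=\xi_{\eta'}-\kappa\xi_\eta$, with $\kappa\in\CC$ chosen so that $\xi$ vanishes at $o$ for $\ep=0$. Its coefficients do not depend on $w$. Modulo $\ep$ it is vertical, hence equal to $g\partial+g_1\partial_w$ with $g_1(0)=0$.

We claim that $g(0)\ne0$. The map $H^1(C_0;\CC)\to H^1(\cO_{C_0})$ is injective, because a non zero holomorphic differential on $\widetilde C_0$ does not vanish over the cusp. So $\xi$ is not zero on $X_0$, and modulo $\ep$ its Hamiltonian is a function on $\Omega$ with non zero differential at $0$. That differential is a multiple of $db$, since $\xi(o)=0$. Hence the coefficient of $y$ in the linear part of $\xi$ is a non zero multiple of $\sigma^{-1}(dy)$. On the other hand $\partial_w$ is a multiple of $\sigma^{-1}(dt)$ at $o$. This proves the claim.

Also $dH_\eta(o)$ is a non zero multiple of $dt$. By Lemma~\ref{hamilton} the coefficient of $\ep\partial_t$ in $\xi$ does not vanish at $o$. After rescaling $\xi$ and $\ep$, the $(x,y,t)$ components of $\xi$ are
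\begin{equation}\label{campo}
\partial+\ep\partial_t+(\text{terms of weight}\ge2).
\end{equation}
Here $\partial+\ep\partial_t$ has weight $1$.

\subsection{The system for $\ep=0$}
Let $\cA'\subset\cA$ be the subalgebra fixed by $a_\eta$ and $a_{\eta'}$. By \eqref{heis} it is an Azumaya algebra of rank $r^2$ on $\cX$. It is preserved by $\hat\xi$ and $\hat\partial_w$. Trivialize it near $o$, compatibly with $\hat\partial_w$. Transport along $\xi$ is then conjugation by the solution of $Y'=\widetilde AY$, where $\widetilde A=\sum_j\ep^jA_j(x,y,t)$ is traceless.

Restrict to $w=\ep=0$. Near a generic point over $D$, the horizontal automorphism $a_\gamma$ diagonalizes $\nabla$ on $\cA'$. A diagonal connection with finite monodromy and moderate growth has logarithmic poles. The Euler field $\mathsf E=2x\partial_x+3y\partial_y+4t\partial_t$ is tangent to the preimage of $D$. Hence $\nabla_{\mathsf E}$ is holomorphic, by Hartogs' theorem. It generates an action of a finite cover of the circle, because $\nabla$ has finite monodromy. Choose the trivialization so that this action is linear and diagonal. Since $[\nabla_{\mathsf E},\nabla_\partial]=\nabla_\partial$, we obtain $A_0=gA^h$, where $A^h_{jk}$ is a weighted homogeneous polynomial of degree $1+l_j-l_k$ for certain $l_j\in\QQ$. We give a monomial of degree $n$ in position $(j,k)$ the weight $n-l_j+l_k$.

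By homogeneity, the monodromy of $Y'=A^hY$ on any smooth affine cubic is that on a Milnor fiber of the cusp. The homology of the Milnor fiber is the orthogonal complement of $\Gamma_0$. By \eqref{heis} the monodromy is therefore projectively the Heisenberg representation of dimension $r$. Around the point at infinity it is a primitive $r$-th root of unity.

\begin{lmm}\label{gauge}
Let $N(x,y,t)$ be a traceless homogeneous polynomial matrix. Suppose that on every smooth cubic $\oint Y^{-1}NY\,d\tau=0$ around the point at infinity, where $Y'=A^hY$ and $\tau$ is the time. Then $N=\partial P-[A^h,P]$ for a traceless homogeneous polynomial matrix $P$.
\end{lmm}
\begin{proof}
By hypothesis the periods of $N$ define a cocycle of the fundamental group $\ZZ^2$ of the complete cubic, with values in $\mathfrak{sl}_r$. This module is a sum of non trivial characters, so it has no cohomology. Thus on each smooth cubic there is a unique single valued solution $P$. By uniqueness it is homogeneous and holomorphic off the singular cubics. It remains to extend it across a generic point of a nodal cubic.

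Split $P$ into diagonal and off-diagonal parts with respect to the monodromy $e_\gamma$ along the vanishing cycle. This monodromy is holomorphic across the nodal cubic and has distinct eigenvalues. The off-diagonal part is obtained by applying $(\Ad e_\gamma-1)^{-1}$ to the period of $N$ along $\gamma$, so it is holomorphic. The diagonal entries satisfy $\partial P_{jj}=N_{jj}$. They are permuted cyclically along a cycle meeting $\gamma$ once, which can be traversed in a bounded region in time $O(|\log s|)$, where $s$ is the distance to the discriminant. Since they add up to zero, they are $O(|\log s|)$. So the singularity is removable.
\end{proof}

\subsection{Proof of Proposition~\ref{riduzione}}
Modulo $\ep$ the field $\xi$ is tangent to compact fibers. Hence $\hat\xi$ generates a formal action of $\CC$ on $\cA'$, and transport around a closed loop in the time plane is trivial. Consider a point of a smooth cubic, and a time loop around one pole of its trajectory under $\partial$. Scale the point by $s\to0$ according to the weights, and the loop by $s^{-1}$. The trajectory of $\xi_{|\ep=0}$ stays in our chart, because $w$ changes by $O(s)$. The monodromy of $Y'=\widetilde AY$ around this loop is scalar of determinant $1$, so it does not depend on $\ep$.

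We claim that after a change of trivialization all terms of $\widetilde A$ have weight $\ge1$. Suppose that this holds up to order $\ep^{j-1}$, and that the part of lowest weight of $\ep^jA_j$ is $\ep^jN$, of weight $m<1$. Rescale also $\ep$ and the trivialization according to the weights. By \eqref{campo}, up to a constant factor the coefficient of $\ep^j$ in the monodromy is
\[
s^{m-1}\Big(\oint Y^{-1}NY\,d\tau+o(1)\Big)+O(1).
\]
So the integral vanishes. With $P$ as in Lemma~\ref{gauge}, the gauge transformation $\exp(-\ep^jP)$ removes $\ep^jN$. It does not affect lower orders in $\ep$, and in order $j$ it adds only terms of higher weight. Finitely many such steps suffice for each $j$, and for large $j$ there are no terms of weight less than $1$. This proves the claim.

Let $A$ be the part of weight $1$ of $\widetilde A$. Letting $s\to0$, we see that along \eqref{painleve} the monodromy of $Y'=AY$ around the above loops is a primitive $r$-th root of unity, to all orders in $\ep$. By analytic continuation in the family of solutions with a pole at the origin, the same holds at every pole. Thus $A$ is a Painlev\'e system.

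Finally, along the nodes the linear parts of $\partial$ and $\xi_\gamma$ have non zero eigenvalues $\pm\sqrt{12x}$ and $\pm2\pi\ii$ respectively. So when $\xi_\gamma$ is written in terms of $\partial$ and $\partial_w$, its coefficients at a node are $\pm2\pi\ii/\sqrt{12x}$ and $0$. Hence the two notions of exponents agree.\qed

\section{The pentagon relation}\label{sec:pentagono}
\subsection{Main result}
Given numbers $u_j$ as in \eqref{etichette} and a primitive $r$-th root of unity $\zeta$, let
\begin{equation}\label{funzione}
m_j=\frac1r-(u_{j+1}-u_j)\in\ZZ,\qquad g(v)=\prod_{j\in\ZZ/r}(1-\zeta^{-j}v)^{m_j}.
\end{equation}
Note that $\sum m_j=1$. We say that $(u_j)$ is \emph{pentagonal} if, for some $\zeta$ and some function
\begin{equation}\label{fi}
\varphi(v)=c\,v^m\,g(c'v)^{\pm1}\qquad(c,c'\in\CC^*,\ m\in\ZZ),
\end{equation}
the recurrence
\begin{equation}\label{ricorrenza}
U_{n-1}U_{n+1}=\varphi(U_n)
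\end{equation}
has period $5$ in the division algebra generated by $U_0,U_1$ with $U_0U_1=\zeta^{\pm1}U_1U_0$. The two signs are independent.

\begin{prp}\label{pentagono}
The exponents of a Painlev\'e system can be labelled as in \eqref{etichette}, and they are pentagonal.
\end{prp}

\subsection{Formal solutions}
A \emph{slice} is a small surface in $\CC^3$ transverse to $\partial$. We identify it with an open set of the $(t,b)$ plane. A path in a cubic from one slice to another determines a holonomy map for $\partial+\ep\partial_t$ and a transport matrix for $Y'=AY$, both holomorphic in $\ep$. Transport acts on $\Mat_r$ by conjugation. This action depends only on the homotopy class of the path in the complete cubic.

In particular, on a slice over smooth cubics we have commuting maps $T_\eta$, for $\eta$ in the homology of the cubic, with lifts to $\Mat_r$. For $\ep=0$ the transport is projectively the Heisenberg representation, because the commutator of two generators is a primitive $r$-th root of unity. Thus each character of order dividing $r$ occurs once in $\Mat_r$, on the line spanned by an invertible matrix.

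Let $J_\gamma=\oint_\gamma y\,dx$. Since $b'=-\ep x$, we have $T_\eta=\mathrm{id}+\ep v_\eta+O(\ep^2)$ with $v_\eta=(\oint_\eta dx/y,-\oint_\eta x\,dx/y)$. For the appropriate sign of the intersection form, Legendre's relation reads
\begin{equation}\label{legendre}
v_\eta(J_\gamma)=2\pi\ii\la\eta,\gamma\ra .
\end{equation}
A \emph{formal solution of charge $\gamma$} is an expression
\[
U=\exp(J_\gamma/r\ep)\,(a_0+\ep a_1+\cdots),
\]
with $a_k$ holomorphic matrices on the slice and $a_0$ invertible, which is invariant under all the $T_\eta$. It propagates by holonomy to other slices.

\begin{lmm}\label{formali}
Formal solutions of each charge exist locally, and are unique up to $\CC[[\ep]]^\times$. If $U,U'$ have charges $\gamma,\gamma'$ with $\la\gamma,\gamma'\ra=\pm1$, then their commutator is a primitive $r$-th root of unity and their $r$-th powers are scalar.
\end{lmm}
\begin{proof}
Let $T_1,T_2$ be the operators on the series $\sum\ep^ka_k$ defined by a basis of cycles. By \eqref{legendre}, $T_k^r\equiv1$ modulo $\ep$. So $T_k=S_k\exp(\ep D_k)$, where $\ep D_k=\frac1r\log T_k^r$, the operator $S_k$ is linear over functions, $S_k^r=1$, and all four operators commute. The invariants of $S_1,S_2$ form a module of rank one. On it $D_1,D_2$ are commuting first order operators, whose symbols are independent by \eqref{legendre}. They define a flat connection, and the formal solutions correspond to its nowhere vanishing flat sections.

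The commutator of $U$ and $U'$ has charge $0$, so it is a scalar series of determinant $1$. It therefore equals the commutator of the leading terms. The $r$-th powers commute with $U$ and $U'$, which generate the matrix algebra.
\end{proof}

\subsection{Passing a nodal cubic}\label{subsec:nodo}
Consider a nodal cubic with vanishing cycle $\gamma$. Near the node, the closed orbits of $\partial$ in the class $\gamma$ define a circle action. Linearizing it, we get coordinates $(x_+,x_-,t)$ in which $\partial=\lambda R$. Here $R=x_+\partial_{x_+}-x_-\partial_{x_-}$, and $\lambda$ is an invertible function of $t$ and $p=x_+x_-$. Transport around these orbits has finite projective order. So in a suitable frame $A_{|\ep=0}=\lambda u$, where $u$ is the diagonal matrix of exponents. As $\exp(2\pi\ii u)$ is the monodromy along $\gamma$, the exponents can be labelled as in \eqref{etichette}.

After a change of $x_\pm$ and of the frame, formal in $\ep$, we have
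\begin{equation}\label{normale}
\partial+\ep\partial_t=\lambda R+\ep\partial_t,\qquad A=\lambda u,\qquad\lambda=\lambda(p,t,\ep),
\end{equation}
where on the right $\partial_t$ refers to the new coordinates. To see this, first remove, order by order, all terms of non zero weight for the circle action. This is possible because $\lambda$ is invertible and invariant. The function $p$ now satisfies an equation $p'=\ep p\,\mu(p,t,\ep)$. Since $t'=\ep$, multiplying $x_-$ by a suitable invertible function of $(p,t,\ep)$ makes $p$ a first integral. By \eqref{etichette}, the remaining part of $A-\lambda u$ is $\ep$ times a diagonal function of $(p,t,\ep)$. It is removed by integrating with respect to $t$.

Let $K=\int\lambda\,dt$, and use $(p,K)$ as coordinates on the slices $\Sigma_\pm=\{x_\pm=c\}$, with $c$ small. By \eqref{normale}, on both slices and for a suitable orientation of $\gamma$,
\begin{equation}\label{passoA}
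T_\gamma(p,K)=(p,K+2\pi\ii\ep),\qquad\text{with transport }\exp(2\pi\ii u).
\end{equation}
The passage from $\Sigma_-$ to $\Sigma_+$ near the node fixes $p$, adds $\ep\log(c^2/p)$ to $K$, and has transport $(c^2/p)^u$.

The return from $\Sigma_+$ to $\Sigma_-$ along the smooth part of the cubic is regular at $p=0$, and its holonomy is the identity modulo $\ep$. It commutes with \eqref{passoA}, the transport matrices commuting up to a primitive $r$-th root of unity. A formal series invariant under $K\mapsto K+2\pi\ii r\ep$ is independent of $K$. Hence the composition of the two passages is
\begin{equation}\label{passoB}
T(p,K)=\big(p+\ep\psi_0(p),\,K-\ep\log p+\ep\psi(p)\big),\qquad\text{with transport }M(p)\,p^{-u}.
\end{equation}
Here $\psi_0,\psi,M$ are series in $\ep$, regular at $p=0$. The matrix $M$ is invertible and maps the $j$-th coordinate line to the $(j+d)$-th one, for some $d$ prime to $r$. By \eqref{legendre}, $\psi_0$ is invertible. Multiplying $p$ by an invertible function of $(p,\ep)$, we arrange that $\psi_0=1$.

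We now write down two matrices invariant under \eqref{passoA} and \eqref{passoB}. Let $\zeta$ be the $r$-th root of unity with $\zeta^d=e^{-2\pi\ii/r}$. The first matrix is
\[
U=e^{2\pi\ii p/r\ep}\diag(\zeta^j).
\]
It is a formal solution of charge $\pm\gamma$. The second has the form
\[
V=e^{K/r\ep}\sum_jN_j(p)\,E_{j+1,j},
\]
where the $E_{j+1,j}$ are elementary matrices. Then $UV=\zeta VU$, and $V$ is invariant under \eqref{passoA}. Invariance under \eqref{passoB} means that
\[
N_{j+d}(p+\ep)=p^{m_j}w_j(p)N_j(p),
\]
with $m_j$ as in \eqref{funzione} and $w_j$ invertible series, regular at $p=0$. Let
\[
\Gamma_\ep(p)=(2\pi)^{-1/2}(r\ep)^{p/r\ep-1/2}\,\Gamma(p/r\ep),
\]
so that $\Gamma_\ep(p+r\ep)=p\,\Gamma_\ep(p)$. A solution is
\begin{equation}\label{gamma}
N_j(p)=R_j(p)\prod_{k=0}^{r-1}\Gamma_\ep(p+k\ep)^{m_{j+kd}},
\end{equation}
where $R_{j+d}(p+\ep)=w_j(p)R_j(p)$. Iterating the last equation $r$ times and taking logarithms, we solve it with each $R_j$ equal to $e^{G(p)/\ep}$ times an invertible series, all regular at $p=0$.

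Let $\ep>0$. For $p$ near the positive axis, Stirling's formula expands $V$ as an invariant expression $V^+=e^{S/r\ep}(a_0+\ep a_1+\cdots)$, where $S-K$ is a function of $p$. Taking determinants gives $v_\eta(S)\in2\pi\ii\ZZ$ for all $\eta$. By \eqref{legendre}, after adding a constant to $G$ we have $S=J_{\gamma'}$ with $\la\gamma,\gamma'\ra=1$. So $V^+$ is a formal solution.

Let $V^-$ be the continuation of $V^+$ to the negative axis through the upper half plane. By the reflection formula, near the negative axis it is $(1-e^{2\pi\ii p/r\ep})\Gamma_\ep(p)$ which has the continued Stirling expansion. Now $e^{2\pi\ii(p+k\ep)/r\ep}=\zeta^{-(j+kd)}U_{jj}$. Hence \eqref{gamma} gives
\begin{equation}\label{salto}
V\sim V^+\quad\text{for }p>0,\qquad V\,g(U)\sim V^-\quad\text{for }p<0 .
\end{equation}

\subsection{Boutroux's sectors}
Let $\mathfrak B$ be the set of $(t,b)\ne0$ for which all the $J_\gamma$ are imaginary. Its description is classical, see \cite{St} and \cite[Section 12.1]{BS}. The quadratic differential $-y^2dx^2$ has real periods, hence no horizontal strips. So it is obtained by gluing five half planes along a planar metric tree with five labelled infinite edges, and each such tree occurs once.

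The trees with one finite edge form five rays $\mathfrak r_n$, $n\in\ZZ/5$, of nodal cubics. Those with two finite edges form five open quadrants $\mathfrak s_n$, bounded by $\mathfrak r_n$ and $\mathfrak r_{n+1}$. On $\mathfrak s_n$ the cycles over the two edges meet once, and they are the vanishing cycles $\gamma_n,\gamma_{n+1}$ of the two rays. Near a point of a ray, the two adjacent quadrants are given by $\mathrm{Re}\,S=0$ and $\pm p>0$.

The weighted action of the fifth roots of unity fixes $\ep$ and rotates this pentagon. It lifts to the linear system; indeed the differences $l_j-l_k$ are integers, because the system is irreducible. Let $U_0$ be the formal solution $U$ attached to a point of $\mathfrak r_0$. It is defined along $\mathfrak s_{-1}\cup\mathfrak r_0\cup\mathfrak s_0$. Let $U_n$ be its image under the rotation taking $\mathfrak r_0$ to $\mathfrak r_n$, and orient $\gamma_n$ so that it is the charge of $U_n$. Then $U_{n+5}=U_n$ and $\la\gamma_{-1},\gamma_0\ra=\la\gamma_0,\gamma_1\ra=\pm1$.

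By Lemma~\ref{formali}, up to powers of $U_0$ and factors in $\CC[[\ep]]^\times$, the solutions $U_1$ and $U_{-1}^{-1}$ are either $V^+$ and $V^-$ in some order, or their inverses. Substitute the relation $V^+=V^-g(U)^{-1}$, suggested by \eqref{salto}, and set $\ep=0$ in the scalar factors. The result is a relation
\begin{equation}\label{scambio}
U_{-1}U_1=\varphi(U_0)
\end{equation}
with $\varphi$ as in \eqref{fi}, and $U_0U_1=\zeta^{\pm1}U_1U_0$. By symmetry the same $\varphi$ occurs at all five rays.

\subsection{Proof of Proposition~\ref{pentagono}}
We follow one solution of \eqref{painleve} once around $\mathfrak B$, as $\ep\to0^+$. All series are truncated at a large order $N$. The letter $C$ denotes constants independent of $N$ and $\ep$.

\emph{Inside a quadrant.} Conjugate $U_n,U_{n+1}$ formally to scalar multiples of two fixed unitary matrices; this is possible by Lemma~\ref{formali}. In that frame the transport of each $T_\eta$ is projectively in the finite group generated by the two matrices, up to $O(\ep^N)$. So during $O(1/\ep)$ steps in a compact region the transport is projectively bounded. Moreover it preserves $U_n$ and $U_{n+1}$ up to a relative error $O(\ep^{N-1})$.

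Suppose that the initial values of $U_n^{\pm1},U_{n+1}^{\pm1}$ are bounded. Taking determinants shows that the real parts of $J_{\gamma_n},J_{\gamma_{n+1}}$ remain $O(\ep)$. By \eqref{legendre} these two functions are local coordinates, and we can change either imaginary part by $\pm2\pi\ep+O(\ep^2)$ at each step. Thus we can follow any compact path in $\mathfrak s_n$ within distance $O(\ep)$, changing slices finitely many times.

\emph{Across a ray.} Suppose that we have reached a point of $\Sigma_-$ near the ray, with $p=-p_0+O(\ep)$ for a small fixed $p_0>0$. Suppose also that $U^r=e^{2\pi\ii p/\ep}$ has a limit in $\CC^*\setminus\{1\}$. Apply $T$ until $p=p_0+O(\ep)$. (The opposite direction is treated by applying $T^{-1}$.) In the model \eqref{passoB}, $|p|$ stays larger than a fixed multiple of $\ep$. The coordinate $K$ changes by $O(p_0|\log p_0|)$, so we stay on the slice.

Each passage near the node takes time $O(|\log\ep|)$. By Gronwall's lemma each true step differs from the model step by $O(\ep^{N-C})$. These errors accumulate at most polynomially in $1/\ep$. For $(p,K)$ this is clear from \eqref{passoB}. For the transport, note that a product of $r$ consecutive matrices $M(p)p^{-u}$ is diagonal, and that the ratios of its entries are $\exp O(\ep/|p|)$. Since $\sum\ep/|p|=O(|\log\ep|)$, all partial products have condition number $O(\ep^{-C})$.

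Therefore the true transport preserves $U$ and $V$ up to $O(\ep^{N-C})$. By \eqref{salto} it carries the initial values of $U$ and $V^-g(U)^{-1}$ to the final values of $U$ and $V^+$, up to $o(1)$. Taking determinants, we see that the final point is within $O(\ep)$ of the next quadrant. The total transport is projectively bounded, because both pairs stay in compact sets of generators of $\Mat_r$. In the limit, then, the transported values satisfy \eqref{scambio}.

\emph{Closing up.} Fix $z_0\in\mathfrak s_0$ on a slice, and let $e_0,e_1$ be the leading coefficients of $U_0,U_1$ at $z_0$. Given $\lambda_0,\lambda_1\in\CC^*$, choose points $z=z_0+O(\ep)$ at which $(U_0,U_1)$ tends to $(W_0,W_1):=(\lambda_0e_0,\lambda_1e_1)$. For generic $\lambda_0,\lambda_1$ the recurrence \eqref{ricorrenza} defines invertible matrices $W_n$ with $W_n^r\neq1$ for $0\le n\le6$. So we can cross the five rays and return to a point $z'=z_0+O(\ep)$ of the same slice. The values of $U_5=U_0$ and $U_6=U_1$ at $z'$, transported back to $z$, tend to $W_5$ and $W_6$.

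The points $z,z'$ lie on one solution of \eqref{painleve}. The time between them is bounded, because $t'=\ep$ and their $t$ coordinates differ by $O(\ep)$. The solution is meromorphic on $\CC$ and all local monodromies are scalar. Hence we may replace our long path in the time plane by a path of bounded length. Along a subsequence the elapsed time converges to a period of the cubic over $z_0$, say along the cycle $\eta$. Then $z'=T_\eta(z)$ for small $\ep$, and the transport is projectively that of $T_\eta$. This transport preserves $U_0$ and $U_1$ up to $O(\ep^N)$. Therefore $W_5=W_0$ and $W_6=W_1$.

The pairs $(\lambda_0e_0,\lambda_1e_1)$ give all irreducible representations of the algebra generated by $U_0^{\pm1},U_1^{\pm1}$. So periodicity holds in its division algebra.\qed

\section{Recurrences of period five}\label{sec:algebra}
\subsection{Main result}
For $\rho\ge2$ let $I_\rho$ be the arithmetic progression of length $\rho$ and step $1/\rho$ centered at $0$. For a coprime factorization $\mathbf r$, let $I_{\mathbf r}=I_{r_1}+\dots+I_{r_s}$. This symmetric set of $r$ numbers determines $\mathbf r$. Indeed
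\[
\sum_{u\in I_{\mathbf r}}e^{2\pi\ii u\tau}=\prod_j\frac{\sin\pi\tau}{\sin(\pi\tau/r_j)}
\]
vanishes at an integer $\tau$ to order $\#\{j: r_j\nmid\tau\}$.

\begin{prp}\label{classifica}
If $(u_j)_{j\in\ZZ/r}$ is pentagonal, then $\{u_j\}=I_{\mathbf r}$ for a coprime factorization $\mathbf r$ of $r$.
\end{prp}

\subsection{Proof of Proposition~\ref{classifica}}
\emph{Step 1: normalization.} Let $\varphi$ grow as $v^{\mu_-}$ at $0$ and as $v^{\mu_+}$ at $\infty$, so that $|\mu_+-\mu_-|=1$. The central elements $U_n^r$ satisfy a commutative recurrence with the same growth exponents. Its logarithmic limit is
\[
a_{n-1}+a_{n+1}=\mu_+\max(a_n,0)+\mu_-\min(a_n,0).
\]
This has period $5$ for generic real initial values, hence for all. The solution with $a_0=0$, $a_1=1$ is then $(0,1,\mu_+,-\mu_-,-1)$. The equation for $n=2$ leaves $(\mu_-,\mu_+)=(0,1)$, $(1,0)$ or $(-1,-2)$, and the equation for $n=3$ excludes the last pair.

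Replacing every $U_n$ by its inverse exchanges the first two cases. Replacing $u_j$ by $-u_{1-j}$ exchanges $\zeta$ and $\zeta^{-1}$ in \eqref{funzione}, and does not affect the conclusion. So we may assume that $U_0U_1=\zeta U_1U_0$ and $\varphi=cg$, where now $g(v)=\prod(1-v/\kappa\zeta^j)^{m_j}$ for some $\kappa\in\CC^*$.

\emph{Step 2: a functional equation.} Write $U=U_0$, $V=U_1$, and $\varphi(v)=c_1v\,\tilde g(1/v)$ with $\tilde g(0)=1$. Then
\begin{align*}
U_3&=cc_1V^{-1}U^{-1}g(V)\,\tilde g\big(c^{-1}g(V)^{-1}U\big),\\
U_{-2}&=cc_1\,\tilde g\big(c^{-1}Vg(U)^{-1}\big)\,g(U)V^{-1}U^{-1}.
\end{align*}
Multiply the equality $U_3=U_{-2}$ on the left by $UV$. We get an identity of power series in $U,V$. Setting $V=0$ gives $\tilde g(v/c)=g(v/\zeta)$. After replacing $U$ by $\zeta U$ the identity becomes
\begin{equation}\label{funzionale}
g(V)\,g\big(g(V)^{-1}U\big)=g\big(Vg(U)^{-1}\big)\,g(U).
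\end{equation}

Let $k$ be the order of vanishing of $g-1$ at $0$. Then $k<r$. Otherwise $\sum m_j\zeta^{-jl}=0$ for $0<l<r$, and all $m_j$ would equal $1/r$. Put
\[
F(v)=g(v)\,g(\zeta v)\cdots g(\zeta^{k-1}v).
\]
Write both sides of \eqref{funzionale} with the powers of $V$ on the left, and compare the coefficients of $V^k$:
\[
g(U)-\frac{g(\zeta^kU)-g(U)}{\zeta^k-1}=\frac{g(U)}{F(U)} .
\]
Since $g(\zeta^kv)/g(v)=F(\zeta v)/F(v)$, this says that $\zeta^kF(v)-F(\zeta v)=\zeta^k-1$. Hence $F(v)=1+v^kG(v^r)$ for a rational function $G$ regular at $0$.

All zeros and finite poles of $F$ are among the points $\kappa\zeta^j$, and $F$ has $k$ more zeros than poles. If $G$ had a finite pole, all these points would be poles of $F$, which is impossible. So $F$ is a polynomial of degree $k$, and $G$ is a non zero constant.

\emph{Step 3: splitting off a factor.} The zeros of $F$ form a coset of the $k$-th roots of unity. Thus $r=k\rho$ with $\rho\ge2$. The order of $F$ at $\kappa\zeta^j$ is $m_j+\dots+m_{j+k-1}$. Hence for some $j_0$
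\begin{equation}\label{differenze}
\frac1\rho-(u_{j+k}-u_j)=\begin{cases}1&\text{if }j\equiv j_0\pmod\rho,\\0&\text{otherwise.}\end{cases}
\end{equation}
Sum \eqref{differenze} over a residue class modulo $k$. We find that every such class contains exactly one $j\equiv j_0\pmod\rho$, so $k$ and $\rho$ are coprime. It now follows from \eqref{differenze} that $u_j=u'_j+u''_j$, where $u'_j$ depends only on $j$ modulo $\rho$ and runs through $I_\rho$, while $u''_j$ depends only on $j$ modulo $k$. If $k=1$ we are done.

Otherwise \eqref{ricorrenza} gives
\[
U_{n-1}^\rho U_{n+1}^\rho=\varphi(U_n)\,\varphi(\zeta U_n)\cdots\varphi(\zeta^{\rho-1}U_n).
\]
The function on the right has order $1/k-(u''_{j+\rho}-u''_j)$ at $\kappa\zeta^j$. This depends only on $j$ modulo $k$, so it is a function of $U_n^\rho$. Hence the elements $U_n^\rho$ show that $(u''_{\rho j})_{j\in\ZZ/k}$ is pentagonal, with the primitive $k$-th root of unity $\zeta^{\rho^2}$. We conclude by induction on $r$.\qed

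\section{Proofs of Theorems~\ref{struttura} and~\ref{conteggio}}\label{sec:fine}
\subsection{Classification of minimal algebras}
\begin{prp}\label{algebre}
Let $(X,\omega)$ be general and let $\cA$ be a minimal algebra of level $r$. There is a unique coprime factorization $\mathbf r$ such that $\cA\cong\bigotimes\cA_j$ with $\cA_j$ basic of level $r_j$. The classes $\beta(\cA_j)$ are basic. The algebra $\cA$ is determined by $\beta(\cA)$ and $\mathbf r$, and $H^0(\cA^0)=H^1(\cA^0)=0$.
\end{prp}
\begin{proof}
By Lemma~\ref{reticolo} and Proposition~\ref{trasporto} we may assume that $X$ is as in Section~\ref{sec:fibre} and that $\cA$ is transverse. The vanishing follows from Proposition~\ref{svanimento}. We prove the existence of the decomposition by induction on $r$, together with the following assertion: a transverse basic algebra of level $r$ has exponents $I_r$.

By Propositions~\ref{riduzione}, \ref{pentagono} and~\ref{classifica}, the exponents of $\cA$ are $I_{\mathbf r}$ for some $\mathbf r=\{r_1,\dots,r_s\}$. Decompose $\beta(\cA)=\sum\alpha_j/r_j$ accordingly. We have $q(\alpha_j+nf)=q(\alpha_j)+2n\,q(\alpha_j,f)$, and $q(\alpha_j,f)$ is prime to $r_j$. So $(\alpha_j+n_jf)/r_j$ is basic for a suitable integer $n_j$. By Corollary~\ref{esistenza} it is the class of a basic algebra $\cA_j$.

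If $s\ge2$, then $\bigotimes\cA_j$ has exponents $I_{\mathbf r}$ by induction. So it is isomorphic to $\cA$ by Proposition~\ref{unicita}. In this case $c_2(\cA)$ is given by \eqref{discgen}, and $\cA$ is not basic. This proves the assertion for level $r$. If $s=1$, the assertion applies to $\cA_1$, and $\cA\cong\cA_1$ by Proposition~\ref{unicita}.

The factorization is unique because $I_{\mathbf r}$ determines $\mathbf r$. The classes of the factors are the components of $\beta(\cA)$, and they are basic by construction. Finally $\beta(\cA)$ and $\mathbf r$ determine $\cA$ by Proposition~\ref{unicita}.
\end{proof}

\subsection{Proof of Theorem~\ref{struttura}}
Stability of a vector bundle is an open condition on the K\"ahler class \cite[Section 5.1]{LT}. Moreover the factors of a stable tensor product are stable. So we may assume that $(X,\omega)$ is general, and apply Proposition~\ref{algebre} to $End\,\cE$.

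The class of $\cA_j$ is a multiple of $c_1(\cE)/r^2$. Hence $\cA_j=End\,\cE_j$ for a bundle $\cE_j$ of level $r_j$. After twisting $\cE_1$ by a line bundle we have $\cE\cong\bigotimes\cE_j$, and the $\cE_j$ are basic. Formula \eqref{discgen} holds because $\Delta(\cE)/r(\cE)^2$ is additive in tensor products. The remaining statements follow from Proposition~\ref{algebre}, since $\Pic X$ is torsion free and hence $End\,\cE$ and $c_1(\cE)$ determine $\cE$.\qed

\subsection{Proof of Theorem~\ref{conteggio}}
A bundle satisfying \eqref{rango} has class $B=h/ir$, and $h/i\in\Lambda$ only if $i=1$. So Item~(1) follows from Lemma~\ref{reticolo}.

Suppose that $r\equiv i\pmod2$. Let $r=\rho k$ with $\rho,k$ coprime, and let $B_\rho$ be the component of $B$ of level $\rho$. If $\rho$ is odd, then $B_\rho=ah/\rho$ with $aik\equiv1\pmod\rho$, and \eqref{classebase} reads
\[
2a^2e+5\equiv0\pmod\rho.
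\]
If $\rho$ is even, then $B_\rho=ah/2\rho$ with $ak\equiv1\pmod{2\rho}$, and \eqref{classebase} reads
\[
a^2e+10+2\rho(\rho-2)\equiv0\pmod{8\rho}.
\]
Multiply by $i^2k^2$ and by $k^2$ respectively, and recall that $e$ is even. We see that $B_\rho$ is basic if and only if $(C_\rho)$ holds. Theorem~\ref{struttura} and Proposition~\ref{algebre} now give the injection in Item~(2).

Suppose that $\NS(X)=\ZZ h$, and let $\mathbf r$ satisfy the congruences. By Corollary~\ref{esistenza} there are basic algebras with classes $B_\rho$, for $\rho\in\mathbf r$. Their tensor product has class $B$. So it is $End\,\cE$ for a modular bundle $\cE$, which satisfies \eqref{rango} after a twist. Since $End\,\cE$ is polystable, so is $\cE$. It is simple by Proposition~\ref{algebre}, hence stable. Thus the map in Item~(2) is bijective for very general $(X,h)$.

By \eqref{discgen} only finitely many discriminants occur. Hence over a complete family of polarized varieties, the relative moduli space of the bundles in $M$ is of finite type \cite{Mar}. The locus where its fiber has a given cardinality is constructible. So the map is bijective on a dense open subset of $\cK^i_e$.\qed

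\end{document}
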